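# Near-Optimal Self-Concordant Barriers for Convex Polynomial Constraints

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an explicit self-concordant barrier for any set in $\mathbb R^n$ given by $m$ convex polynomial inequalities of fixed degree. Its parameter is $O(n\ln^3(4mn))$, which is optimal up to the logarithmic factor. For the epigraph of a convex quartic polynomial, the parameter is $O(n)$. The barrier, its gradient, and its Hessian can be computed to any accuracy in deterministic polynomial time, and no certificate of convexity is needed. We average each constraint over an ellipsoid and regularize the average by the squared norm of the gradient. Self-concordance then follows because convexity makes the third derivative small compared with the averaged Hessian. We also give a path-following method that solves convex polynomial programs in $\tilde O(\sqrt n\ln\frac1\varepsilon)$ passes over the coefficients, where cutting-plane methods use $\tilde O(n\ln\frac1\varepsilon)$ passes.

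**Keywords:** interior-point methods, self-concordant barriers, convex polynomials, gradient regularization, Lewis weights, global complexity bounds

## 1 Introduction

**Motivation.** Interior-point methods apply to a convex set as soon as we can evaluate a self-concordant barrier for it. If the barrier has parameter $\nu$, a linear function can be minimized in $O(\sqrt\nu\ln\frac1\varepsilon)$ Newton steps [20]. Every convex body in $\mathbb R^n$ admits a barrier with $\nu=O(n)$, such as the universal [20, 15], entropic [5], or canonical [10] one. However, these functions are defined by high-dimensional integrals or by a partial differential equation, and no deterministic polynomial-time procedure for evaluating them is known. Finding computable barriers with nearly optimal parameter remains a largely open problem [15].

There has been progress for linear descriptions. After the volumetric barrier of Vaidya [23], Lee and Sidford [14] obtained $\nu=\tilde O(n)$ for polytopes. Very recently, Song and Zhang [22] extended this to linear matrix inequalities, which cover convex quadratic constraints.

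The next natural class consists of the sets

$$
Q=\{x\in\mathbb R^n:\ f_i(x)<0,\ \ 1\le i\le m\},\tag{1}
$$

where the $f_i$ are convex polynomials of degree at most $p$. The minimization of such polynomials became a topical question with the development of tensor methods [18]. It was shown to be solvable in polynomial time only in 2025, by Slot, Steurer, and Wiedmer [21], who used the ellipsoid method.

Newton-type results need additional structure. For sos-convex polynomials there is a semidefinite lifting [9, 13], but not every convex polynomial is sos-convex [3], and recognizing convexity is NP-hard [2]. Linearly convergent second-order methods are known for structured quartic objectives [6], and for general quartic objectives with a rate depending either on a condition number or on a quartic subproblem [19]. A cubic polynomial can be minimized over its region of convexity by path-following [24]. To our knowledge, even for one general convex quartic inequality, no barrier was known that is computable in deterministic polynomial time and has a parameter polynomial in $n$.

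In this paper, we construct such a barrier for all sets (1), with a nearly optimal parameter. Our starting point is the analysis of the regularized Newton method by Doikov, Mishchenko, and Nesterov [8]. Building on [18], they showed that the third derivative of a convex function is absorbed by a Hessian regularized according to the norm of the gradient. We use this mechanism to build a barrier.

Let $\xi=r\zeta$, where $\zeta$ is a standard Gaussian vector and $r$ is independent and uniform on $[1,2]$. For $x\in Q$ and an invertible matrix $C$, we define the *regularized model* of the $i$th constraint and a number $\rho_i=\rho_i(x,C)>0$ by

$$
\boxed{\ \mathcal M_i(x,C)=\mathbb E f_i(x+C\xi)+\delta\,\frac{\|C^\top\nabla f_i(x)\|^2}{|f_i(x)|},\qquad \mathcal M_i(x,C/\rho_i)=0.\ }\tag{2}
$$

The constant $\delta>0$ depends only on $p$. The model is an explicit polynomial in $C$, so finding $\rho_i$ is a univariate problem. Up to a scaling factor, our barrier is

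$$
\boxed{\ F(x)=\min_{\det C\neq0}\Big\{\frac1k\sum_{i=1}^m\rho_i(x,C)^k-\ln|\det C|\Big\},\qquad k=\ln(4mn).\ }\tag{3}
$$

### 1.1 Contributions

**Table 1.** Barriers for sets in $\mathbb R^n$. The degree $p$ is fixed.

| Construction | Constraints | Parameter | Deterministic polynomial time |
|---|---|---|---|
| Universal, entropic, canonical [20, 5, 10] | any convex | $O(n)$ | not known |
| Lee–Sidford [14] | linear | $\tilde O(n)$ | yes |
| Song–Zhang [22] | linear matrix inequalities | $\tilde O(n)$ | yes |
| Semidefinite lifting [9, 13] | sos-convex polynomial | $O(m+n^{p/2})$ | yes |
| **This paper** | **any convex polynomial** | $\tilde O(n)$ | **yes** |

Section 2 contains two dimension-free or nearly dimension-free inequalities for averaged derivatives of polynomials. In Section 3, we use them to estimate the first three derivatives of $\ln\rho_i$.

In Section 4, we prove that a multiple of $F$ is a self-concordant barrier (Theorem 1). Its parameter does not depend on the coefficients of the polynomials.

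**Table 2.** The parameter of our barrier, up to factors depending only on $p$.

| | $p\le4$ | general $p$ |
|---|---|---|
| $m=1$ | $n$ | $n\ln(4n)$ |
| $m\ge2$ | $n\ln^2(4mn)$ | $n\ln^2(4mn)\ln(4n)$ |

In Section 5, we show how to compute $F$ and its derivatives (Theorem 2 and Corollary 2).

In Section 6, we develop a path-following method with $\tilde O(\sqrt n\ln\frac1\varepsilon)$ steps, each costing $O(mn^p+n^3)$ operations (Theorem 3). The best cutting-plane methods [23, 12] make $\tilde O(n\ln\frac1\varepsilon)$ calls to a separation oracle, and one call costs $O(mn^p)$ for dense polynomials. Thus, for dense problems of degree $p\ge4$, we improve the arithmetic complexity by a factor of $\sqrt n$, up to logarithms.

### 1.2 Notation

We write $\|\cdot\|$ for the Euclidean norm and for the induced operator norm, $\|\cdot\|_F$ for the Frobenius norm, and $B(x,d)$ for an open ball. Directional derivatives are denoted by $\nabla^jf(x)[h]^j$.

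The degree bound $p\ge2$ is fixed. The letter $c$ and the symbols $\lesssim$ and $O(\cdot)$ stand for constants depending only on $p$. The symbol $\tilde O$ also hides powers of $\ln(4mn)$.

We assume that the $f_i$ are non-constant and that $Q$ is nonempty and contains no straight line. Along the direction of such a line all $f_i$ would be constant, so it could be factored out.

A smooth convex function $\mathcal F$ on $Q$ is a *$\nu$-self-concordant barrier* if it tends to $+\infty$ at the boundary and

$$
|\nabla^3\mathcal F(x)[h]^3|\le2\big(\nabla^2\mathcal F(x)[h]^2\big)^{3/2},\qquad \langle\nabla\mathcal F(x),h\rangle^2\le\nu\,\nabla^2\mathcal F(x)[h]^2.\tag{4}
$$

We use three standard facts.

- *Equivalence of norms.* If a polynomial of degree at most $p$ in at most three variables is bounded by $1$ on a fixed set with nonempty interior, then its coefficients are $O(1)$.
- *Hypercontractivity* [11, Theorem 5.10]. For any polynomial $q$ of degree at most $p$ on $\mathbb R^n$, we have $(\mathbb Eq(\zeta)^2)^{1/2}\lesssim\mathbb E|q(\zeta)|$, uniformly in $n$.
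- *Gaussian integration by parts.* For any polynomial $q$,

$$
\mathbb E[\xi_j\,q(\xi)]=\mathbb E[r^2\,\partial_jq(\xi)].\tag{5}
$$

We count arithmetic operations over the reals. Finding the root of a univariate convex polynomial and diagonalizing a symmetric matrix are treated as exact operations, the latter at cost $O(n^3)$.

### 1.3 Overview of the Main Ideas

**Weakness of the Third Derivative.** Let $f$ be convex with $L$-Lipschitz third derivative. Since the Hessian is nonnegative at all points at distance $\tau$ from $x$, we have

$$
\|\nabla^3f(x)[h]^2\|\le\frac1\tau\nabla^2f(x)[h]^2+\frac{\tau L}2\|h\|^2.\tag{6}
$$

This is the inequality behind Lemma 4 in [8]. It says that a regularized Hessian dominates the third derivative, which is what self-concordance requires. However, it involves a fixed norm and a constant $L$, while the barrier parameter must be free of both.

**Averaging.** For polynomials, we replace the right-hand side of (6) by the mean of the Hessian over an ellipsoid $x+C\xi$. The resulting inequality is affine-invariant, and its constant depends only on the degree. The ellipsoid then becomes a variable of the construction.

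**Gradient Regularization.** The mean $\mathbb Ef_i(x+C\xi)$ ignores the linear part of $f_i$, so it does not keep the ellipsoid feasible. The gradient term in (2) corrects this. That term need not be convex, because its second derivative contains $\nabla^3f_i$. As in [8], convexity of $f_i$ allows us to absorb this contribution.

**Many Constraints.** To remove the dependence on $m$, we maximize the volume of the ellipsoid under a penalty of high power. This device goes back to Lewis [16] (see also [7]), and its use for barriers is due to Lee and Sidford [14]. For linear constraints, (3) is a barrier of their type.

## 2 Averaged Derivatives

We first show that the mean of a nonnegative polynomial controls its derivatives. A related one-dimensional argument appears in [1, Lemma 5].

**Lemma 1.** *Let $q\ge0$ be a polynomial of degree at most $p$, and put $\bar q=\mathbb Eq(\xi)$. There is a constant $c_0\ge1$, depending only on $p$, such that for $|s|\le2$ and $\|y\|\le1$,*

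$$
\mathbb Eq(s\zeta)\le c_0\bar q,\qquad q(y)\le c_0\bar q,\qquad\|\nabla q(0)\|\le c_0\bar q.\tag{7}
$$

*Moreover, for any vector $h$, symmetric matrix $E$, and $\alpha\in\mathbb R$,*

$$
\big|\mathbb E\langle\nabla q(s\zeta),\,h+(E+\alpha I)s\zeta\rangle\big|\lesssim(\|h\|+\|E\|_F+|\alpha|)\,\bar q.\tag{8}
$$

*Proof.* Let $\|h\|\le1$ and $\|E\|_F\le1$. Consider the nonnegative polynomial

$$
\pi(s,s_1,s_2)=\mathbb Eq(s\zeta+s_1h+s_2E\zeta).
$$

Since $\int_1^2\pi(s,0,0)\,ds=\bar q$, equivalence of norms gives $\pi(s,0,0)\lesssim\bar q$ on $[1,2]$.

Let $s\in[1,2]$, $|s_1|\le1$, and $|s_2|\le\frac14$. The argument of $q$ equals $s\zeta'$, where $\zeta'$ is Gaussian with mean $z$, $\|z\|\le1$. The covariance of $\zeta'$ has eigenvalues $1+\epsilon_j$ with $\sum_j\epsilon_j^2\le(9/16)^2$. In its eigenbasis, the density of $\zeta'$ relative to $\zeta$ has second moment

$$
\prod_j(1-\epsilon_j^2)^{-1/2}\exp\Big(\frac{z_j^2}{1-\epsilon_j}\Big),
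$$

which is bounded by an absolute constant. By the Cauchy–Schwarz inequality and hypercontractivity,

$$
\pi(s,s_1,s_2)\lesssim\big(\mathbb Eq(s\zeta)^2\big)^{1/2}\lesssim\pi(s,0,0)\lesssim\bar q.
$$

Thus $\pi\lesssim\bar q$ on a fixed box, and all coefficients of $\pi$ are $O(\bar q)$.

The bounds (7) concern $\pi(s,0,0)$, $\pi(0,1,0)$, and $\partial_{s_1}\pi(0,0,0)$. The three terms in (8) are $\partial_{s_1}\pi$, $s\,\partial_{s_2}\pi$, and $\alpha s\,\partial_s\pi$ at the point $(s,0,0)$. For general $h$ and $E$, we use linearity. $\square$

By conditioning on $r$, we may replace $s\zeta$ in Lemma 1 by $t\xi$ for any $t\in[0,1]$. We may also insert the bounded weight $r^2$ under the expectation.

Taking $q=\nabla^2f(x+\cdot)[h]^2$, we obtain our version of (6).

**Corollary 1.** *For a convex polynomial $f$ of degree at most $p$,*

$$
\|\nabla^3f(x)[h]^2\|\le c_0\,\mathbb E\nabla^2f(x+\xi)[h]^2.\tag{9}
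$$

We also need to average the Hessian along a direction that depends on the point. Put $\ell=1$ if $p\le4$, and $\ell=\ln(4n)$ otherwise.

**Lemma 2.** *Let $g$ be a convex polynomial of degree at most $p$, and let $H=\mathbb E[r^2\nabla^2g(\xi)]$. For any symmetric $E$,*

$$
\mathbb E\nabla^2g(\xi)[E\xi]^2\lesssim\ell\,\|H\|\,\|E\|_F^2.\tag{10}
$$

*Proof.* Denote the left-hand side by $|E|_g^2$. By convexity, $|\cdot|_g$ is a seminorm.

Let $\Pi$ be an orthogonal projector of rank $j$. The polynomial $\chi(t)=\mathbb Eg((I-\Pi)\xi+t\Pi\xi)$ is convex and even, and $\chi'(1)=\operatorname{tr}(\Pi H)$ by (5). Hence $0\le\chi(t)-\chi(0)\le j\|H\|$ on $[-1,1]$, and therefore $|\Pi|_g^2=\chi''(1)\lesssim j\|H\|$.

Let $E\succeq0$ have eigenvalues $\lambda_1\ge\dots\ge\lambda_n\ge\lambda_{n+1}=0$. Then $E=\sum_j(\lambda_j-\lambda_{j+1})\Pi_j$ with projectors $\Pi_j$ of rank $j$, and

$$
|E|_g\lesssim\|H\|^{1/2}\sum_j\lambda_j\big(\sqrt j-\sqrt{j-1}\big)\le\|H\|^{1/2}\|E\|_F\sqrt{1+\ln n}.
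$$

A general $E$ is split into its positive and negative parts.

Now let $p\le4$, and work in an eigenbasis of $E$. The constants $g_{ij}=\partial_i^2\partial_j^2g$ are nonnegative, since $\partial_i^2g$ is a nonnegative quadratic. Also, $H_{ii}\ge\frac12\mathbb E[r^4]\sum_jg_{ij}$. Applying (5) twice and using $2\lambda_i\lambda_j\le\lambda_i^2+\lambda_j^2$, we get

$$
|E|_g^2=\operatorname{tr}(E^2H)+\mathbb E[r^4]\sum_{i,j}\lambda_i\lambda_jg_{ij}\le3\operatorname{tr}(E^2H).\qquad\square
$$

## 3 Gradient Regularization of a Constraint

In this section we consider one constraint and omit its index. From now on,

$$
\delta=\frac1{16c_0^2}.
$$

Let $f(x)<0$ and let $C$ be invertible. The function $\tau\mapsto\mathcal M(x,\tau C)$ is an even convex polynomial, negative at zero. It is non-constant: this follows from the gradient term if $f$ is affine, and from the mean otherwise. Hence it has exactly one positive root, and this root is simple.

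Thus $\rho(x,C)$ is well defined and smooth. It is positively homogeneous of degree one in $C$, and $\rho(x,CO)=\rho(x,C)$ for orthogonal $O$.

Fix $(x,C)$ and normalize the polynomial:

$$
g(y)=\frac{f(x+Cy/\rho)}{|f(x)|},\qquad G=\nabla g(0),\qquad S=\nabla^2g(0),\qquad H=\mathbb E[r^2\nabla^2g(\xi)].
$$

The polynomial $q_0(y)=g(y)+1-\langle G,y\rangle$ is convex and nonnegative, and $q_0(0)=0$. With $\chi(t)=\mathbb Eq_0(t\xi)$, the equation for $\rho$ reads

$$
\chi(1)+\delta\|G\|^2=1.\tag{11}
$$

In particular, $\|G\|\le\delta^{-1/2}$. Since $\chi$ is even and convex, we have $0\le\chi\le1$ on $[-1,1]$. Therefore, for $t\in[0,1]$,

$$
\mathbb E\nabla^2g(t\xi)[\xi]^2=\chi''(t)\lesssim1,\qquad \mathbb E[r^2\operatorname{tr}\nabla^2g(t\xi)]=\frac{\chi'(t)}t\lesssim1.\tag{12}
$$

At $t=0$ this gives $\|S\|\lesssim1$. Define

$$
\kappa=\operatorname{tr}H+2\delta\|G\|^2,\qquad P=\frac1\kappa\big(H+2\delta GG^\top\big).\tag{13}
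$$

Then $P\succeq0$ and $\operatorname{tr}P=1$. Since $\operatorname{tr}H=\chi'(1)\ge\chi(1)$, we also have $1\le\kappa\lesssim1$.

The number $\rho$ measures the size of the ellipsoid relative to the constraint.

**Lemma 3.** *We have $f(x+Cy)<0$ whenever $\|y\|\le1/(c\rho)$. Conversely, if $f<0$ on $B(x,d)$, then $\rho(x,C)\lesssim\sqrt n\,\|C\|/d$.*

*Proof.* By (7) and (11), $q_0\lesssim1$ on the unit ball. By convexity, $q_0(y)\lesssim\|y\|$ there. Hence $g(y)\le-1+O(\|y\|)$, which proves the first claim.

For the second claim, convexity gives $|f(x+h)-f(x)|\le|f(x)|$ for $\|h\|\le d$. Applying equivalence of norms on each line through $x$, we obtain $\|\nabla f(x)\|\lesssim|f(x)|/d$ and

$$
|f(x+h)-f(x)|\lesssim|f(x)|\big(\|h\|/d+(\|h\|/d)^p\big)\qquad\text{for all }h.
$$

Since $\mathbb E\|\xi\|^j\lesssim n^{j/2}$ for $j\le p$, we get $\mathcal M(x,\tau C)<0$ for $\tau=d/(c\sqrt n\|C\|)$. $\square$

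We differentiate along the curves

$$
t\mapsto\big(x+tCu,\ Ce^{tE}\big),\qquad u\in\mathbb R^n,\quad E=E^\top.\tag{14}
$$

Let $\theta(t)$ be the value of $\ln\rho$ on this curve. Derivatives without an argument are taken at $t=0$. Put

$$
h=\rho u,\qquad D=E-\theta'I,\qquad\beta=\|h\|+\|E\|_F,
$$

$$
\mathcal A=\langle Ph,h\rangle+\operatorname{tr}(PE^2),\qquad\mathcal B=\mathbb E\nabla^2g(\xi)[E\xi]^2.
$$

To write the equation for $\rho$ along (14), introduce

$$
\Gamma(t)=e^{tD}\nabla g(th),\qquad\sigma(t)=-g(th),\qquad\omega(t)=\|\Gamma(t)\|^2/\sigma(t),
$$

$$
\Omega(t,\tau)=J(t,\tau)+\delta e^{2\tau}\omega(t),\qquad J(t,\tau)=\mathbb Eg\big(th+e^{tD+\tau I}\xi\big).\tag{15}
$$

Then $\Omega(t,\tau(t))\equiv0$ for $\tau(t)=\theta(0)+t\theta'-\theta(t)$. We have $\tau(0)=\tau'(0)=0$ and $\Omega_\tau=\kappa$ at the origin. Differentiating three times, we obtain

$$
\Omega_t=0,\qquad\kappa\theta''=\Omega_{tt},\qquad\kappa\theta'''=\Omega_{ttt}-3\Omega_{t\tau}\theta''.\tag{16}
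$$

**Lemma 4.** *If $u=0$, then $\theta'=\operatorname{tr}(PE)$. In general,*

$$
(\theta')^2\lesssim\mathcal A\le\beta^2.\tag{17}
$$

*Proof.* We have $\Gamma'=DG+Sh$ and $\sigma'=-\langle G,h\rangle$. By (5), the equation $\Omega_t=0$ becomes

$$
\kappa\theta'=\kappa\operatorname{tr}(PE)+\mathbb E\langle\nabla g(\xi),h\rangle+\delta\big(2\langle G,Sh\rangle+\|G\|^2\langle G,h\rangle\big).
$$

This proves the first claim.

By (13), $\operatorname{tr}(PE)^2\le\mathcal A$ and $\langle G,h\rangle^2\lesssim\mathcal A$. Lemma 1 gives $\mathbb E\nabla^2g(t\xi)[h]^2\lesssim\langle Hh,h\rangle\lesssim\mathcal A$ for $t\in[0,1]$. In particular, $\|Sh\|^2\le\|S\|\langle Sh,h\rangle\lesssim\mathcal A$. Finally, by the Cauchy–Schwarz inequality and (12),

$$
|\mathbb E\langle\nabla g(\xi)-G,h\rangle|\le\int_0^1\big|\mathbb E\nabla^2g(t\xi)[\xi,h]\big|\,dt\lesssim\sqrt{\mathcal A}.\qquad\square
$$

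In particular, $\|D\|\lesssim\beta$. For the higher derivatives, put $v(y)=h+Dy$ and consider two nonnegative polynomials of degree at most $p$:

$$
q_1(y)=\nabla^2g(y)[v(y)]^2,\qquad q_2(y)=\operatorname{tr}\big(D^2\nabla^2g(y)\big).
$$

Direct differentiation gives

$$
\Gamma''=D^2G+2DSh+\nabla^3g(0)[h]^2=D^2G+\nabla q_1(0).\tag{18}
$$

Thus the third derivative of $g$ enters $\Gamma''$ through the gradient of a nonnegative polynomial, and Lemma 1 can absorb it.

**Lemma 5.** *We have*

$$
\theta''\ge\operatorname{tr}(PD^2)+\frac{\bar q_1}{2\kappa},\qquad\langle G,h\rangle^2\lesssim\theta''.\tag{19}
$$

*Moreover,*

$$
\operatorname{tr}(PE^2)\le2\big((\theta')^2+\theta''\big),\qquad\mathcal A\lesssim(\theta')^2+\theta''+\mathcal B,\qquad\theta''\lesssim\mathcal A+\mathcal B.\tag{20}
$$

*Proof.* By (5),

$$
J_{tt}=\bar q_1+\mathbb E\langle\nabla g(\xi),D^2\xi\rangle=\bar q_1+\operatorname{tr}(D^2H).
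$$

Using (18) and $\sigma''=-q_1(0)$, we find

$$
\omega''=2\|\Gamma'-\sigma'G\|^2+2\|DG\|^2+2\langle G,\nabla q_1(0)\rangle+\|G\|^2q_1(0).\tag{21}
$$

Only the third term can be negative. By (7), (11), and the choice of $\delta$,

$$
2\delta|\langle G,\nabla q_1(0)\rangle|\le2\sqrt\delta\,c_0\bar q_1=\tfrac12\bar q_1.
$$

Hence $\kappa\theta''\ge\frac12\bar q_1+\operatorname{tr}(D^2H)+2\delta\|DG\|^2$, which is the first inequality in (19). Together with $\|Sh\|^2\lesssim q_1(0)\lesssim\bar q_1$, it yields

$$
\bar q_1+\bar q_2+\|DG\|^2+\|\Gamma'\|^2\lesssim\theta''.\tag{22}
$$

Next, consider the polynomial $\mu(t)=\mathbb E\langle\nabla g(t\xi),v(t\xi)\rangle$. We have $\mu(0)=\langle G,h\rangle$, $\mu(1)=J_t$, and

$$
\mu'(t)=\mathbb E\nabla^2g(t\xi)[\xi,v(t\xi)]+t\,\mathbb E\big[r^2\operatorname{tr}(D\nabla^2g(t\xi))\big].
$$

By the Cauchy–Schwarz inequality, (12), (7), and (22), for $t\in[0,1]$,

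$$
|\mu'(t)|\lesssim\big(\mathbb Eq_1(t\xi)\big)^{1/2}+\big(\mathbb Eq_2(t\xi)\big)^{1/2}\lesssim\sqrt{\theta''}.
$$

The equation $\Omega_t=0$ can be written as

$$
(1+\delta\|G\|^2)\langle G,h\rangle=\mu(0)-\mu(1)-2\delta\langle G,\Gamma'\rangle.
$$

Its right-hand side is $O(\sqrt{\theta''})$, which completes (19).

The first inequality in (20) follows from $E=D+\theta'I$. For the second, we write $h=v(\xi)-E\xi+\theta'\xi$ and use (12) to get

$$
\langle Hh,h\rangle\lesssim\bar q_1+\mathcal B+(\theta')^2.
$$

We then apply (13) and (19).

For the third inequality, (21) gives $\theta''\lesssim\bar q_1+\operatorname{tr}(PD^2)+\langle G,h\rangle^2$. The same decomposition gives $\bar q_1\lesssim\langle Hh,h\rangle+\mathcal B+(\theta')^2$. It remains to use (17). $\square$

**Lemma 6.** *We have $|\theta'''|\lesssim\beta\,\theta''$.*

*Proof.* By (16), it suffices to bound three quantities.

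**1. The mean: $|J_{ttt}|\lesssim\beta\theta''$.** All functions in this step are evaluated at $\xi$. We have

$$
J_{ttt}=\mathbb E\big[\nabla^3g[v]^3+3\nabla^2g[v,D^2\xi]+\langle\nabla g,D^3\xi\rangle\big].
$$

Differentiating $q_1$ gives

$$
\nabla^3g[v]^3=\langle\nabla q_1,v\rangle-2\nabla^2g[v,Dh]-2\nabla^2g[v,D^2\xi].
$$

Put $q_3=\operatorname{tr}(D^3\nabla^2g)$. By (5),

$$
\mathbb E\nabla^2g[v,D^2\xi]=\mathbb E\big[r^2(\langle\nabla q_2,v\rangle+q_3)\big],\qquad\mathbb E\langle\nabla g,D^3\xi\rangle=\mathbb E[r^2q_3].
$$

Therefore,

$$
J_{ttt}=\mathbb E\big[\langle\nabla q_1,v\rangle+r^2\langle\nabla q_2,v\rangle-2\nabla^2g[v,Dh]+2r^2q_3\big].
$$

By (8) with $\alpha=-\theta'$, the first two terms contribute $O(\beta(\bar q_1+\bar q_2))$. For the other two, we use

$$
|\nabla^2g[v,Dh]|\le\|h\|\sqrt{q_1q_2},\qquad|q_3|\le\|D\|\,q_2.
$$

The claim follows from (22).

**2. The gradient term: $|\omega'''|\lesssim\beta\theta''$.** For $\|y\|\le1$, inequalities (7) and (22) give

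$$
0\le\nabla^2g(y)[h]^2\le2q_1(y)+2q_2(y)\lesssim\theta''.
$$

Restricting this polynomial to lines through the origin, we bound its gradient and Hessian at zero:

$$
\|\nabla^3g(0)[h]^2\|\lesssim\theta'',\qquad\|\nabla^4g(0)[h]^2\|\lesssim\theta''.
$$

Since $\|\nabla q_1(0)\|\lesssim\theta''$, identity (18) also gives $\|DSh\|\lesssim\theta''$. Consequently,

$$
\|\Gamma'\|\lesssim\min\{\beta,\sqrt{\theta''}\},\qquad\|\Gamma''-D^2G\|\lesssim\theta'',
$$

$$
\|\Gamma'''-D^3G\|=\big\|3D^2Sh+3D\nabla^3g(0)[h]^2+\nabla^4g(0)[h]^3\big\|\lesssim\beta\theta''.
$$

Call a scalar function of $t$ *tame* if its value and its first three derivatives at zero are, respectively,

$$
O(1),\qquad O(\min\{\beta,\sqrt{\theta''}\}),\qquad O(\theta''),\qquad O(\beta\theta'').
$$

The estimates above, together with $\|DG\|^2\lesssim\theta''$ and $\|D\|\lesssim\beta$, show that $\|\Gamma\|^2$ is tame. The function $\sigma$ is tame as well: $\sigma(0)=1$, and its derivatives are $-\langle G,h\rangle$, $-q_1(0)$, and $-\nabla^3g(0)[h]^3$. By the chain and product rules, $1/\sigma$ and $\omega$ are tame.

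**3. The mixed derivative: $|\Omega_{t\tau}|\lesssim\beta$.** Since $J_t(0,\tau)=\mu(e^\tau)$, we have $\Omega_{t\tau}=\mu'(1)+2\delta\omega'$. Step 2 gives $|\omega'|\lesssim\beta$. Further,

$$
\mu(t)=\langle G,h\rangle+\mathbb E\langle\nabla q_0(t\xi),v(t\xi)\rangle.
$$

By (8) and $\bar q_0\le1$, this polynomial is $O(\beta)$ on $[0,1]$. Hence $|\mu'(1)|\lesssim\beta$. $\square$

## 4 Barrier Function

We return to all $m$ constraints and attach the index $i$ to the objects of Section 3. Denote

$$
\phi(x,C)=\frac1k\sum_i\rho_i^k,\qquad\Psi(x,C)=\phi(x,C)-\ln|\det C|,
$$

$$
w_i=\rho_i^k,\qquad W=\sum_iw_iP_i,\qquad\bar\rho=\max_i\rho_i.
$$

Thus $F(x)=\min_C\Psi(x,C)$ and $\operatorname{tr}W=\sum_iw_i$. Along the curve (14), the function $\ln|\det C|$ is affine with slope $\operatorname{tr}E$, and

$$
\begin{aligned}
\phi'&=\sum_iw_i\theta_i',\qquad\phi''=\sum_iw_i\big(k(\theta_i')^2+\theta_i''\big),\\
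\phi'''&=\sum_iw_i\big(k^2(\theta_i')^3+3k\theta_i'\theta_i''+\theta_i'''\big).
\end{aligned}\tag{23}
$$

For $u=0$, Lemma 4 gives $\Psi'=\operatorname{tr}((W-I)E)$.

At time $t$, the curve (14) is again a curve of the same form, with direction $(e^{-tE}u,E)$. Hence Lemma 5 shows that $\Psi$ is convex along the whole curve, as long as it stays in $Q$. Every invertible matrix can be written as $Ce^EO$ with $O$ orthogonal. Therefore, $C$ minimizes $\Psi(x,\cdot)$ if and only if $W=I$.

**Lemma 7.** *For all $(x,C)$ and $(u,E)$,*

$$
\operatorname{tr}(WE^2)\le2\phi'',\qquad(\phi')^2\le\operatorname{tr}W\cdot\phi'',\qquad|\phi'''|\lesssim k\big(\bar\rho\|u\|+\|E\|_F\big)\phi''.\tag{24}
$$

*If $\|W-I\|\le\frac12$, then $\bar\rho\le e$, $\|C^\top\nabla_x\phi\|\lesssim\sqrt n$, and*

$$
\frac1\ell\big(\|u\|^2+\|E\|_F^2\big)\lesssim\phi''\lesssim k\big(\|u\|^2+\|E\|_F^2\big).\tag{25}
$$

*Proof.* The three bounds in (24) follow from (23), using, respectively, (20), the Cauchy–Schwarz inequality, and Lemmas 4 and 6. They use only that $k\ge1$.

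Let $\|W-I\|\le\frac12$. Then $w_i\le\frac32n\le e^k$, so $\bar\rho\le e$, and

$$
\sum_iw_i\mathcal A_i\le e^2\langle Wu,u\rangle+\operatorname{tr}(WE^2)\lesssim\|u\|^2+\|E\|_F^2.
$$

For $E=0$, this and (17) give $|\phi'|\lesssim\sqrt n\|u\|$, which is the bound on the gradient.

Apply Lemma 2 to the convex polynomial $\sum_iw_ig_i$. Its averaged Hessian is $\sum_iw_iH_i\preceq cW$, so

$$
\sum_iw_i\mathcal B_i\lesssim\ell\|E\|_F^2.
$$

Since $\ell\le k$, the upper bound in (25) follows from (17), (20), and (23).

For the lower bound, (24) gives $\|E\|_F^2\le4\phi''$. Summing the middle inequality in (20), we get

$$
\sum_iw_i\rho_i^2\langle P_iu,u\rangle\lesssim\phi''+\ell\|E\|_F^2\lesssim\ell\phi''.\tag{26}
$$

The indices with $w_i\le\frac1{4m}$ contribute at most $\frac14\|u\|^2$ to $\langle Wu,u\rangle\ge\frac12\|u\|^2$. For all other indices, $\rho_i\ge(4m)^{-1/k}\ge e^{-1}$. Hence the left-hand side of (26) is at least $\|u\|^2/(4e^2)$. $\square$

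We can now prove our main result.

**Theorem 1.** *Let $Q$ be given by (1). There is a number $M\lesssim k\sqrt\ell$ such that $\mathcal F=\frac{M^2}4F$ is a self-concordant barrier for $Q$ with parameter*

$$
\nu=\tfrac32M^2n\ \lesssim\ n\,\ell\,\ln^2(4mn).
$$

*For $m=1$, one can take $M\lesssim\sqrt\ell$, and then $\nu\lesssim n\ell$.*

*Proof.* **Existence of the minimum.** Let $R(x)=\sup\{\|h\|:x\pm h\in Q\}$. This function is bounded on bounded subsets of $Q$, since otherwise the closure of $Q$, and hence $Q$, would contain a line. By Lemma 3,

$$
x+Cy\in Q\quad\text{for }\|y\|\le1/(c\bar\rho).\tag{27}
$$

Thus $\|C\|\lesssim\bar\rho R(x)$. It follows that the sublevel sets of $\Psi(x,\cdot)$ are compact sets of invertible matrices, so the minimum is attained.

**Behaviour at the boundary.** At a minimizer, $W=I$ and $\bar\rho\le e$. By (27), all singular values of $C$ are $O(R(x))$, and the smallest is $O(\operatorname{dist}(x,\partial Q))$. Hence $F(x)\ge-\ln|\det C|\to+\infty$ as $x$ tends to a boundary point.

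**Derivatives.** Fix $x$ and a minimizer $C$, and consider $\tilde\Psi(u,E)=\Psi(x+Cu,Ce^E)$. By (24), its Hessian in $E$ at the origin is positive definite. The implicit function theorem gives a smooth map $E_*(u)$ with $E_*(0)=0$ along which $\nabla_E\tilde\Psi=0$.

At these points $W=I$, so they are global minimizers in $C$. Therefore $F(x+Cu)=\tilde\Psi(u,E_*(u))$, and $F$ is smooth.

Fix $u$, and let $E$ be the derivative of $E_*$ at zero in the direction $u$. Then $E_*(tu)-tE=O(t^2)$, and by stationarity $\tilde\Psi(tu,tE)-F(x+tCu)=O(t^4)$. Consequently, along the curve (14) with this $E$,

$$
\langle\nabla F(x),Cu\rangle=\phi'-\operatorname{tr}E,\qquad\nabla^2F(x)[Cu]^2=\phi'',\qquad\nabla^3F(x)[Cu]^3=\phi'''.
$$

**Self-concordance.** By (25), the Hessian of $F$ is positive definite. By (24) and (25),

$$
|\phi'''|\le M(\phi'')^{3/2},\qquad M\lesssim k\sqrt\ell.
$$

By (24) with $W=I$, we have $|\phi'-\operatorname{tr}E|\le(1+\sqrt2)\sqrt{n\phi''}$. Thus $\langle\nabla F(x),h\rangle^2\le6n\nabla^2F(x)[h]^2$. Scaling by $M^2/4$ gives (4).

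**One constraint.** If $m=1$, homogeneity of $\rho$ shows that changing $k$ in (3) only adds a constant to $F$. So we may estimate the derivatives of $F$ with $k=1$. Inequalities (24) and (26) remain valid for this value. At the minimizer $w_1P_1=I$, and (26) reads $\rho_1^2\|u\|^2\lesssim\ell\phi''$. Now (24) gives $M\lesssim\sqrt\ell$. $\square$

**Remark 1.** Every self-concordant barrier for a cube in $\mathbb R^n$ has $\nu\ge n$ [20, Proposition 2.3.6]. Hence, on the class (1), Theorem 1 is optimal up to the logarithmic factors.

**Example 1.** Let $f$ be any convex quartic polynomial on $\mathbb R^n$. Applying Theorem 1 to the single constraint $f(x)-t<0$, we get an $O(n)$-self-concordant barrier for the epigraph of $f$, with an absolute constant.

## 5 Computing the Barrier

Let us first estimate the cost of the basic quantities. Put $\Sigma=CC^\top$ and $\Delta_\Sigma=\sum_{i,j}\Sigma_{ij}\partial_i\partial_j$. Then

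$$
\mathbb Ef(x+\tau C\xi)=\sum_{j\le p/2}\frac{\tau^{2j}\,\mathbb E[r^{2j}]}{2^jj!}\,(\Delta_\Sigma^jf)(x).
$$

The averaged gradient and the weighted averaged Hessian have expansions of the same form. The operator $\Delta_\Sigma$ maps a monomial to at most $p^2$ monomials, so all these expansions cost $O(n^p)$ operations. The formula in the proof of Lemma 4 then gives $\nabla_x\ln\rho_i$. When forming $W$, we sum over the constraints before multiplying by $C^\top$ and $C$. Hence $\phi$, $\nabla_x\phi$, and $W$ are computed in $O(mn^p+n^3)$ operations.

For $b\in\mathbb R^n$, put $\Psi_b(x,C)=\langle b,x\rangle+\Psi(x,C)$. Its gradient in the coordinates $(u,E)$, and the norm of this gradient, are

$$
g_u=C^\top(b+\nabla_x\phi),\qquad g_E=W-I,\qquad\gamma=\big(\|g_u\|^2+\|g_E\|_F^2\big)^{1/2}.
$$

Our methods consist of the steps

$$
\boxed{\ x_+=x-\tfrac1K\,Cg_u,\qquad C_+=C\exp\big(-\tfrac1K\,g_E\big),\ }\tag{28}
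$$

where $K$ is given by the next lemma. In the *frozen* version of the step, we replace $g_u$ by zero, both in (28) and in $\gamma$, and minimize over $C$ only.

The following stability argument is in the style of [4].

**Lemma 8.** *There is a number $K$ with $2\le K\lesssim k$ and the following property. If $\|W-I\|\le\frac12$ and $\|u\|^2+\|E\|_F^2=1$, then for $0\le t\le1/K$ the curve (14) stays in $Q$ and*

$$
1/K\le\phi''(t)\le K.
$$

*For $u=0$, this remains true if one more constraint is added to $\phi$ without changing $k$.*

*Proof.* Feasibility follows from (27) and $\bar\rho\le e$. By (17), $|\theta_i'(t)|\lesssim\rho_i(t)+1$ for $t\le1$. Hence $\rho_i(t)\le2e$ on an interval of length $1/c$.

On this interval, (24) gives $|\phi'''(t)|\lesssim k\phi''(t)$. So $\phi''(t)$ stays within a factor of two of $\phi''(0)$ for $t\le1/(ck)$. It remains to use (25) and $\ell\le k$.

The number of constraints was used only to bound $\|u\|$ at the end of the proof of Lemma 7. This gives the last claim. $\square$

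Put $\gamma_*=1/(4K^3)$.

**Lemma 9.** *Suppose that $\gamma\le\gamma_*$ at $(x,C)$. Then $\Psi_b$ attains its minimum at a point $(x+Cu,Ce^E)$ with $\|u\|\le1$, and*

$$
\Psi_b(x,C)-\min\Psi_b\le\tfrac K2\gamma^2.
$$

*The steps (28) started at this point remain feasible, and after $j$ steps*

$$
\gamma_j\le K(1-K^{-2})^{j/2}\gamma_0.
$$

*The same statements hold for the frozen version.*

*Proof.* Write $\Delta=\Psi_b-\inf\Psi_b$. Consider any point with $\gamma\le\bar\gamma:=1/(2K^2)$, so that Lemma 8 applies.

Along each curve (14) with a unit direction, $\Psi_b'(t)\ge-\gamma+t/K$ on $[0,1/K]$. By convexity, $\Psi_b$ is nondecreasing for $t\ge K\gamma$. These curves reach every feasible pair, up to an orthogonal factor in $C$. Therefore the minimum is attained at some $t\le K\gamma\le1$, and $\Delta\le\frac K2\gamma^2$.

The step (28) follows the antigradient curve for time $\gamma/K$. By Lemma 8, $\Psi_b$ does not increase along it, and its total decrease is at least $\gamma^2/(2K)$. Thus

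$$
\gamma^2\le2K\Delta,\qquad\Delta_+\le(1-K^{-2})\Delta.
$$

Finally, join the consecutive steps into one continuous trajectory. As long as $\gamma\le\bar\gamma$ on it, we have $\gamma^2\le2K\Delta_0\le K^2\gamma_0^2\le\bar\gamma^2/4$. By continuity, $\gamma$ never reaches $\bar\gamma$. Hence the displayed inequalities hold at every step. $\square$

By *centering* we mean repeating (28) until $\gamma\le\gamma_*/2$. Starting from $\gamma\le\gamma_*$, this takes $O(k^2\ln(2k))$ steps.

To find a first centered matrix, we surround $x$ by a small ball and gradually enlarge it. Below, $c_1$ is a sufficiently large constant depending only on $p$.

> **Algorithm 1** (Evaluation of the Barrier)
>
> **Input:** $x$, $d$, and $R$ such that $B(x,d)\subseteq Q\cap(2x-Q)\subseteq B(x,R)$; accuracy $\varepsilon\in(0,1)$.
>
> 1. Set $\varrho=\gamma_*d/c_1$ and $C=n^{1/k}\varrho\sqrt{3/(7n)}\,I$. Add the constraint $f_0(y)=\|y-x\|^2-\varrho^2<0$.
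> 2. While $\varrho<c_1\sqrt nR/\gamma_*$: multiply $\varrho$ by $\exp\big(\gamma_*/(4k\sqrt n)\big)$ and center with $x$ frozen.
> 3. Remove $f_0$. Make frozen steps until $\gamma\le\gamma_*/2$ and $K\gamma^2\le2\varepsilon$.

**Theorem 2.** *Algorithm 1 returns a matrix $C$ with $0\le\Psi(x,C)-F(x)\le\varepsilon$ after*

$$
O\Big(k^7\sqrt n\,\ln\frac{2nR}d+k^2\ln\frac1\varepsilon\Big)
$$

*steps, each costing $O(mn^p+n^3)$ operations.*

*Proof.* Since $\mathbb E[r^2]=7/3$ and $\nabla f_0(x)=0$, we have

$$
\rho_0=\sqrt{7/3}\,\|C\|_F/\varrho,\qquad P_0=C^\top C/\|C\|_F^2.
$$

Initially, $w_0P_0=I$. For $i\ge1$, Lemma 3 gives $\rho_i\lesssim\varrho/d$, so $\rho_i\le\gamma_*/e$ if $c_1$ is large. Therefore $\gamma\le\sum_{i\ge1}w_i\le me^{-k}\gamma_*\le\gamma_*/2$.

An update of $\varrho$ multiplies $w_0P_0$ by $\exp(-\gamma_*/(4\sqrt n))$ and leaves the other terms of $W$ unchanged. Since $0\preceq w_0P_0\preceq W\preceq\frac32I$, it changes $\gamma$ by at most $\gamma_*/2$. Hence Lemma 9 applies after each update.

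At a centered point, $\|C\|\lesssim R$ by (27). At the end of the loop we thus have $w_0\le\gamma_*/2$, and Lemma 9 also applies after $f_0$ is removed.

The loop makes $O(k^4\sqrt n\ln(2nkR/d))$ updates, each followed by $O(k^2\ln(2k))$ steps. The last stage takes $O(k^2\ln(2k/\varepsilon))$ steps. $\square$

We recall two properties of a $\nu$-self-concordant barrier [17, Section 5.3]. For $x,y\in Q$,

$$
\langle\nabla\mathcal F(x),y-x\rangle\le\nu,\tag{29}
$$

and if the left-hand side is nonnegative, then $\nabla^2\mathcal F(x)[y-x]^2\le(\nu+2\sqrt\nu)^2$.

**Corollary 2.** *For fixed $p$, the quantities $\mathcal F(x)$, $d\,\nabla\mathcal F(x)$, and $d^2\nabla^2\mathcal F(x)$ can be computed deterministically with error $\varepsilon$ in time polynomial in $m$, $n$, $\ln(R/d)$, and $\ln(1/\varepsilon)$.*

*Proof.* At every point of $B(x,d/2)$, the input condition of Algorithm 1 holds with $d/2$ and $2R$. On this ball, the second property above gives $\|\nabla^2\mathcal F\|\le(6\nu/d)^2$. By (4), the third directional derivatives along unit vectors are at most $2(6\nu/d)^3$.

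Hence finite differences recover the gradient and the Hessian from $O(n^2)$ values of $\mathcal F$, computed with an error polynomially small in $\varepsilon/(n\nu)$. Theorem 2 provides these values. $\square$

## 6 Path-Following Method

Consider the problem

$$
\inf_{x\in Q}\ \langle a,x\rangle,\qquad B(x_0,d)\subseteq Q\subseteq B(x_0,R),\qquad a\neq0.
$$

A convex polynomial objective is reduced to this form by adding one variable.

By Theorem 1, the standard two-stage path-following scheme [20] applies to $\mathcal F$. However, we do not need to evaluate the barrier from scratch at each iteration. By (25), the matrix $CC^\top$ already approximates $\nabla^2F(x)^{-1}$ within logarithmic factors. So we follow the same two paths while updating $x$ and $C$ together.

Let $c_2$ be a sufficiently large constant depending only on $p$, and put $\eta=\gamma_*/(c_2\sqrt n)$.

> **Algorithm 2** (Path-Following for Convex Polynomial Constraints)
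>
> **Input:** $x_0$, $d$, $R$, $a$, and $\varepsilon\in(0,1)$.
>
> 1. Set $x=x_0$. Compute $C$ by Algorithm 1 with accuracy $1/2$. Set $b=-\nabla_x\phi(x,C)$.
> 2. While $\|b\|R>\gamma_*/c_2$: set $b:=(1-\eta)b$ and center.
> 3. Set $b=\gamma_*a/(c_2R\|a\|)$ and center.
> 4. While $\|b\|R<c_2n/\varepsilon$: set $b:=(1+\eta)b$ and center.

**Theorem 3.** *Algorithm 2 returns a point $x\in Q$ with*

$$
\langle a,x\rangle-\inf_{y\in Q}\langle a,y\rangle\le\varepsilon\|a\|R.
$$

*The total number of steps (28), including those of Algorithm 1, is*

$$
O\Big(\sqrt n\,\ln^7(4mn)\,\ln\frac{2nR}{d\varepsilon}\Big),
$$

*and each step costs $O(mn^p+n^3)$ operations.*

*Proof.* After line 1, we have $g_u=0$ and $\gamma\le\gamma_*/2$. At any centered point, Lemma 7 and (27) give

$$
\|C^\top b\|\le\gamma+\|C^\top\nabla_x\phi\|\lesssim\sqrt n,\qquad\|C\|\lesssim R.\tag{30}
$$

Hence, for large $c_2$, each change of $b$ in lines 2–4 increases $\gamma$ by at most $\gamma_*/2$. Thus Lemma 9 applies to every centering.

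Let us bound the initial vector $b$. By Lemma 3 and (30), we have $0\le\phi(y,C)\le m(c\sqrt nR/d)^k$ for $y\in B(x_0,d/2)$. Since $\phi(\cdot,C)$ is convex, the same expression bounds $\|b\|d/2$. Therefore $\ln(\|b\|R)\lesssim k\ln(2nR/d)$.

It follows that lines 2–4 make $O\big(k^4\sqrt n\ln\frac{2nR}{d\varepsilon}\big)$ updates of $b$. Each is followed by $O(k^2\ln(2k))$ steps. Together with Theorem 2, this gives the stated count.

It remains to check the accuracy. For the final $b$, let $x_b$ be the minimizer of $\langle b,\cdot\rangle+F$. By Lemma 9, $x_b=x+Cu$ with $\|u\|\le1$. Moreover, $b=-\nabla F(x_b)$. By (29) and (30), for every $y\in Q$,

$$
\langle b,x-y\rangle=\langle b,x-x_b\rangle+\langle\nabla F(x_b),y-x_b\rangle\le\|C^\top b\|+6n\lesssim n.
$$

Since $b$ is a positive multiple of $a$ and $\|b\|R\ge c_2n/\varepsilon$, the claim follows. $\square$

## 7 Discussion

We have shown that convex polynomial constraints of any fixed degree admit an explicit barrier whose parameter matches that of the universal barrier up to logarithmic factors. The only structure used is convexity and the bound on the degree. The resulting method makes $\tilde O(\sqrt n\ln\frac1\varepsilon)$ passes over the data.

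Our bounds are stated for fixed $p$. We did not track the dependence on the degree, and the use of hypercontractivity alone costs a factor exponential in $p$. It would be useful to make this dependence polynomial, and to treat sparse polynomials, for which the expansions of Section 5 may be much larger than the input.

We have also worked in the real-number model and from a strictly feasible starting point. A bit-complexity analysis, combined with the solution bounds of [21], is a natural next step.

Finally, we made no attempt to optimize the logarithmic factors. For one constraint, the only such factor in the barrier parameter comes from Lemma 2, and it disappears for quartics. We do not know whether it can be removed for higher degrees.
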